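# tt* geometry of flag manifolds, via periodic monopoles

Claude

*Autonomous unpublished manuscript*

We prove that the small quantum cohomology of every flag manifold $G/P$ has a smooth, positive definite tt* metric for all values of the quantum parameters. In [Am-Gu] the Gromov-Witten invariants of $G/B$ were recovered from the quantum D-module by a Birkhoff factorization. With an Iwasawa factorization in its place, the same D-module should produce a solution of the tt* equations of Cecotti and Vafa [Ce-Va], that is, a pluriharmonic map (see [Gu1]). However, the real form involved is not compact, so the factorization may fail or give an indefinite metric. Iritani [Ir2] specified the real structure by means of the Gamma class, and proved that neither happens near the large radius limit.

Global results were known for toric Fano manifolds, from mirror symmetry and Sabbah's theorem on tame functions ([Ir1], [Sa]). For $\mathbb CP^n$ there is also a direct approach through the tt*-Toda equations ([Gu-It-Li]; see [Gu2] for a recent account), and Grassmannians can be reached from $\mathbb CP^n$ by exterior powers. We know of no earlier global result for $G/B$ with $G$ simple of rank at least two.

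Our method uses no mirror. Cecotti, Gaiotto and Vafa [Ce-Ga-Va] observed that an equivariant parameter turns tt* geometry into a periodic monopole on $\mathbb R^3$; see [Fe-Zh] for the relation with shift operators. We construct this monopole from Gromov-Witten theory, show that it is nonsingular far from the axis, and use the maximum principle to exclude singularities elsewhere.

In §1 we state the results. In §2 we introduce the equivariant parameter, and in §3 we prove the maximum principle. The boundary condition which it needs is verified in §4. In §5 and §6 we treat small values of the quantum parameters and complete the proof.

## §1 Quantum cohomology and the Iwasawa factorization

Write $z^\dagger=-1/\bar z$. A *Hermitian loop* is a holomorphic map $S$ from $\mathbb C^*$ to invertible matrices such that $S(z^\dagger)^*=S(z)$. It has a Birkhoff factorization $S=S_+\operatorname{diag}(z^{k_i})S_-$, where $S_+$ is holomorphic and invertible on $\mathbb C$, and $S_-$ is so on $\mathbb CP^1\setminus\{0\}$ ([Pr-Se], Chapter 8). The symmetry implies $\sum k_i=0$.

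**Definition 1.1.** The loop $S$ is *pure* if all $k_i$ vanish. In that case, by uniqueness of the factorization,
$$S(z)=b(z)\,h\,b(z^\dagger)^*,$$
where $b$ is holomorphic and invertible on $\mathbb C$, $b(0)=I$, and $h$ is a constant Hermitian matrix. The loop is *polarized* if it is pure and $h>0$.

We shall use three standard facts.

(B1) $S$ is pure if and only if there is no nonzero entire row vector $m(z)$ such that $mS$ vanishes at $\infty$.

(B2) Purity is an open condition, and $b,h$ depend smoothly on $S$. Hence the signature of $h$ is constant in a connected family of pure loops.

(B3) Purity means that the bundle on $\mathbb CP^1$ with transition matrix $S$ is trivial. A bundle is trivial if its transition matrices, on a fixed open cover, are sufficiently close to $I$.

Let $X$ be a Fano manifold of dimension $n$ with no odd cohomology. Let $\tau\in H^2(X;\mathbb C)$, and let $\star$ be the small quantum product at $q^\beta=e^{\tau\cdot\beta}$. The normalized fundamental solution $M=M(z)$ of the quantum D-module is defined by
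$$(M\alpha,\alpha')=(\alpha,\alpha')+\sum_{\beta\ne0}q^\beta\Big\langle\alpha,\frac{\alpha'}{z-\psi}\Big\rangle_{0,2,\beta}.$$
Put $\hat\Gamma_\pm=\prod_j\Gamma(1\pm x_j)$, where the $x_j$ are the Chern roots of $TX$. Let $z^{\deg}$ multiply $H^{2d}X$ by $z^d$. For a real homogeneous basis $(e_a)$ of $H^*X$, define
$$S(z)_{ab}=(-1)^n\int_X e^{\tau+\bar\tau}\,\frac{\hat\Gamma_-}{\hat\Gamma_+}\ \big(z^{\deg}M(z)e_a\big)\ \overline{\big((z^\dagger)^{\deg}M(z^\dagger)e_b\big)}.\tag{1.1}$$
Up to a constant, this is the Euler pairing of the Gamma integral structure with one argument conjugated (see (2.4) below). So Definition 1.1, applied to $S$, is the condition "pure and polarized" of [Ir2]. Where it holds, $h$ is the tt* metric: together with the Higgs field given by quantum multiplication, it satisfies the tt* equations ([He], [Ir2]).

**Theorem 1.2.** *For $X=G/P$, the loop (1.1) is polarized for every $\tau\in H^2(X;\mathbb C)$.*

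Thus the tt* metric of $G/P$ is smooth and positive definite on the whole torus of quantum parameters. For $G/B$, the pluriharmonic map associated with the quantum Toda D-module has no singularities.

We shall prove a more general statement.

**Theorem 1.3.** *Let $X$ be a Fano manifold with an action of an algebraic torus $T$ such that*

*(i) there are finitely many fixed points $p$;*

*(ii) each weight of each tangent space $T_pX$ is a primitive character of $T$;*

*(iii) the sums $\mu_p$ of the weights of $T_pX$ are pairwise distinct.*

*Then the loop (1.1) is polarized for every $\tau\in H^2(X;\mathbb C)$.*

For $G/P$, take the maximal torus of the adjoint group. The tangent weights are roots, which are primitive in the root lattice. The $\mu_p$ form the Weyl orbit of a weight with stabilizer $W_P$. So Theorem 1.2 is a special case, as is the known theorem for toric Fano manifolds.

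## §2 The equivariant loop

From now on $X$ is as in Theorem 1.3 and all classes are equivariant. Lift $\tau$ and the $e_a$ to $H_T^*X$, keeping the $e_a$ real and homogeneous, and write $c_1=c_1^T(X)$. Let $\eta\in\mathfrak t=\operatorname{Lie}T$ be the equivariant parameter, and put $u=\eta/z$. We write $m_p$ for the restriction of a class $m$ to $p$. Products $\prod_w$ are over the weights of $T_pX$, and $\Gamma_p(u)=\prod_w\Gamma(1+w(u))$.

Fix $\tau^0$, and put $\tau=\tau^0+c_1\log y$ with $0<y\le1$. The equivariant fundamental solution $M=\sum_jM_jy^j$ satisfies
$$zy\,\partial_yM=M\,(c_1\star)-c_1M.\tag{2.1}$$
By virtual localization, the matrices $M_j$ in the basis $(e_a)$ are rational, with poles only at $z=0$ and on hyperplanes $w(u)\in\mathbb Z\setminus\{0\}$, where $w$ is a tangent weight. Since $X$ is Fano, $c_1\star$ is polynomial in $y$, so (2.1) shows that the series converges off these hyperplanes. It is invertible there, its inverse being the adjoint of $M(-z)$.

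Let $\mathcal K$ be the sheaf of $\mathcal O_{\mathfrak t}$-modules spanned by the vectors $(\operatorname{ch}(E)_p(2\pi iu))_p$, for $E\in K_T(X)$. It is free, and invariant under translation by cocharacters. Let $u_0\in\mathfrak t$ and $\zeta=\exp(2\pi iu_0)$. The localization theorem (see [Ro]) gives the following description of the stalk.

(K) The stalk $\mathcal K_{u_0}$ is the ring spanned by the vectors $(\alpha_p(u-u_0))_p$, for $\alpha\in H_T^*(X^\zeta)$.

In particular, let $V$ be a $T$-bundle on $X^\zeta$, and let $f$ be holomorphic and nonzero at $0$. Then the product of the $f(w(u-u_0))$ over the weights of $V_p$ defines a unit of $\mathcal K_{u_0}$. This may be applied separately to each component of $X^\zeta$ and each eigenbundle of $\zeta$.

For a class $m$ at the equivariant parameter $\eta=zu$, define
$$\Phi(m)_p=e^{\tau_p(u)}\,z^{-\mu_p(u)}\,\Gamma_p(u)^{-1}\,(Mm)_p,\tag{2.2}$$
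using a branch of $\log z$. This is the inverse of Iritani's Gamma framing, up to a scalar factor.

We need the shift operators of [Ir3], Theorem 3.14 and Corollary 3.16. For each cocharacter $k$ there is an invertible operator $\mathbb S_k$ on $H_T^*(X)[z]$, with $\mathbb S_kf(\eta)=f(\eta-kz)\mathbb S_k$, such that
$$(M\mathbb S_km)_p(\eta)=e^{-\tau_p(k)}z^{\mu_p(k)}\frac{\Gamma_p(u)}{\Gamma_p(u-k)}\,(Mm)_p(\eta-kz).$$
Here we have rescaled the operator of [Ir3] by a constant. Since $X$ is Fano, homogeneity shows that its matrix is polynomial in $\eta,z$ and continuous in $y$. The identity says that
$$\Phi(\mathbb S_km)(u)=\Phi(m)(u-k).\tag{2.3}$$

**Proposition 2.1.** *For each $z\neq0$, $\Phi$ is an isomorphism from $H_T^*(X)\otimes\mathcal O_{\mathfrak t}$ onto $\mathcal K$. It depends holomorphically on $\log z$.*

*Proof.* Suppose first that no tangent weight takes a nonzero integer value at $u_0$. Then $X^\zeta$ is the zero locus of the vector field $u_0$, since every component contains a fixed point, where the tangent spaces agree. By (K) and cohomological localization, $H_T^*(X)\otimes\mathcal O$ and $\mathcal K$ have the same stalk at $u_0$. Moreover $M$ is invertible at $u_0$, and the other factors in (2.2) are units. So $\Phi$ is an isomorphism near $u_0$.

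Next suppose that the only tangent weights with integer values at $u_0$ are $\pm w$. By (ii) there is a cocharacter $k$ with $w(k)=w(u_0)$, and (2.3) reduces this case to the first.

The remaining points form an analytic set of codimension two. By Hartogs' theorem, $\Phi$ and its inverse extend across it. ∎

Now restrict to a one-parameter subgroup on which the tangent weights are nonzero and the $\mu_p$ are distinct. *From here on $T=\mathbb C^*$, the $w$ and $\mu_p$ are integers, and $\eta,u,\tau_p$ are complex numbers.* Let $N$ be a positive common multiple of all the $w$ and all the nonzero $\mu_p-\mu_{p'}$, and put $\mathcal R=N^{-1}\mathbb Z$.

Let $Z$ be $X$ or a fixed locus $X^\zeta$. The two Białynicki-Birula decompositions of $Z$ give bases of $K_T(Z)$ and $H_T^*Z$ indexed by the fixed points.

- In the *descending* basis, the element indexed by $p$ vanishes at all $p'$ with $\mu_{p'}>\mu_p$. Its restriction to $p$ is the Euler class of the negative weights of $T_pZ$.
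- In the *ascending* basis, it vanishes at all $p'$ with $\mu_{p'}<\mu_p$. Its restriction to $p$ is the Euler class of the positive weights.

Any family with the same triangularity and the same diagonal entries is again a basis.

Put
$$\gamma_p(u)=e^{2(\operatorname{Re}\tau_p)u}\prod_w\frac{\Gamma(-wu)}{\Gamma(1+wu)},\qquad S(u,z)_{ab}=\sum_p\gamma_p(u)\,(Me_a)_p(u,z)\,\overline{(Me_b)_p(\bar u,z^\dagger)}.$$

**Lemma 2.2.** *The matrix $S(u,z)$ is holomorphic and invertible on $\mathbb C\times\mathbb C^*$. It satisfies $S(\bar u,z^\dagger)^*=S(u,z)$, and $S(0,z)$ is the loop (1.1). If $\Sigma(\eta,z)$ is the matrix of $\mathbb S_1$, then*
$$S(u-1,z)=\Sigma(zu,z)\,S(u,z)\,\Sigma(z^\dagger\bar u,z^\dagger)^*.$$

*Proof.* Take $\log z^\dagger=\pi i-\overline{\log z}$. The formula $\Gamma(-v)\Gamma(1+v)=-\pi/\sin\pi v$ gives
$$S(u,z)_{ab}=(2\pi i)^n\sum_p\frac{\Phi(e_a)_p(u,z)\,\overline{\Phi(e_b)_p(\bar u,z^\dagger)}}{\prod_w(1-e^{2\pi iwu})}.\tag{2.4}$$
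Up to a twist by the canonical bundle, the sum is the Euler pairing on $K_T(X)$, which is perfect and periodic in $u$. So the first and last assertions follow from Proposition 2.1 and (2.3). The symmetry is clear, and the value at $u=0$ is given by the localization formula. ∎

For $x=(\lambda,t)\in\mathbb C\times\mathbb R$, put
$$u_x(z)=\lambda/z+t-\bar\lambda z,\qquad \eta_x(z)=zu_x(z),\qquad |x|^2=t^2+4|\lambda|^2.$$
Since $u_x(z^\dagger)=\overline{u_x(z)}$, the formula $S_{x,y}(z)=S(u_x(z),z)$ defines a Hermitian loop. By Lemma 2.2, purity and polarization of $S_{x,y}$ are invariant under $t\mapsto t+1$. Theorem 1.3 is the case $x=0$, $y=1$ of the following.

**Theorem 2.3.** *The loop $S_{x,y}$ is polarized for all $x\in\mathbb C\times\mathbb R$ and $0<y\le1$.*

## §3 The maximum principle

The next lemma is an instance of Ward's construction [Wa]. Its use for a priori estimates is in the spirit of [Do].

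**Lemma 3.1.** *Fix $y$, and suppose that $S_{x,y}$ is polarized for all $x$. Write $S_{x,y}(z)=L(x,z)L(x,z^\dagger)^*$ with $L=bh^{1/2}$. Then, for each $z\in\mathbb C^*$ and each entire function $f$, the function $|f(u_x(z))|^2\|L(x,z)\|^2$ is subharmonic for $\partial_\lambda\partial_{\bar\lambda}+\partial_t^2$. Here $\|\cdot\|$ is the Hilbert-Schmidt norm.*

*Proof.* The vector fields $D_1=z\partial_\lambda-\partial_t$ and $D_2=\partial_{\bar\lambda}+z\partial_t$ annihilate $u_x(z)$, hence also $S_{x,y}$. Writing $L^\dagger=L(x,z^\dagger)^*$, we get
$$A_i:=L^{-1}D_iL=-(D_iL^\dagger)(L^\dagger)^{-1}.$$
The first expression is entire in $z$, and the second is $O(z)$ at infinity. So $A_1=a+za'$, with $a,a'$ functions of $x$. Taking adjoints gives $A_2(z)=zA_1(z^\dagger)^*=za^*-a'^*$.

Define operators on row vectors by
$$\nabla\psi=\partial_\lambda\psi-\psi a',\quad \bar\nabla\psi=\partial_{\bar\lambda}\psi+\psi a'^*,\quad P\psi=\partial_t\psi+\psi a,\quad \bar P\psi=\partial_t\psi-\psi a^*.$$
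The rows of $f(u_x(z))L$ satisfy
$$z\nabla\psi=P\psi,\qquad \bar\nabla\psi=-z\bar P\psi.$$
Since $L$ is invertible, $[z\nabla-P,\bar\nabla+z\bar P]=0$ for all $z$. Thus $[\nabla,\bar P]=0$ and $[\nabla,\bar\nabla]=[P,\bar P]$. Consequently
$$(\bar\nabla\nabla+P\bar P)\psi=(\nabla\bar\nabla+\bar PP)\psi=-z\nabla\bar P\psi+z\bar P\nabla\psi=0.$$
We have $\partial_\lambda\langle\psi,\psi'\rangle=\langle\nabla\psi,\psi'\rangle+\langle\psi,\bar\nabla\psi'\rangle$, and the same rule holds for $\partial_t$ with $P,\bar P$ in either order. Therefore
$$(\partial_\lambda\partial_{\bar\lambda}+\partial_t^2)|\psi|^2=|\nabla\psi|^2+|\bar\nabla\psi|^2+|P\psi|^2+|\bar P\psi|^2\ge0.\qquad∎$$

**Proposition 3.2.** *Theorem 2.3 follows from these two statements.*

*(A) There is $\lambda_0$ such that $S_{x,y}$ is pure whenever $|\lambda|\ge\lambda_0$ and $0<y\le1$.*

*(B) There is $y_0>0$ such that $S_{x,y}$ is polarized for all $x$ whenever $y\le y_0$.*

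*Proof.* By (B2), the loops in (A) are polarized. Let $I$ be the set of $y\in[y_0,1]$ such that $S_{x,y}$ is polarized for all $x$. It contains $y_0$. It is open, since the cylinder $|\lambda|\le\lambda_0$ is compact modulo $t\mapsto t+1$. We show that it is closed.

Let $|z|=1$ and $|\lambda|\le\lambda_0$, so that $|e^{-u_x(z)^2}|\le Ce^{-t^2}$. By Lemma 2.2, a unit translation in $t$ multiplies $L$ by a polynomial matrix on the left and a unitary matrix on the right. Hence
$$\|L(\lambda,t,z)\|\le e^{C|t|\log(2+|t|)}\sup_{|t'|\le1}\|L(\lambda,t',z)\|,$$
with $C$ independent of $y\in[y_0,1]$.

For $y\in I$, the subharmonic function $|e^{-u_x(z)^2}|^2\|L\|^2$ therefore tends to zero at both ends of the cylinder. On the side $|\lambda|=\lambda_0$ it is bounded uniformly in $y$ and $z$, by (A) and compactness. By the maximum principle, $L$ is uniformly bounded for $y\in I$, $|\lambda|\le\lambda_0$, $|t|\le1$ and $|z|=1$.

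The same then holds for $L^{-1}=L^\dagger S_{x,y}^{-1}$. So $L^{\pm1}$ are uniformly bounded for $|z|\le1$. The formula $L=S_{x,y}(L^\dagger)^{-1}$ shows that they are locally uniformly bounded on $\mathbb C$. By Montel's theorem, the factorization $S_{x,y}=LL^\dagger$ persists at any limit point of $I$. ∎

## §4 Away from the axis

For $\eta\ne0$ we use the restrictions $m_p$ as coordinates on $H_T^*X$. By homogeneity, $M$ is then a function of $u$ and $\varepsilon=y/\eta$. The form of the next factorization goes back to Givental [Gi]; we need a uniform estimate.

**Lemma 4.1.** *We have $M=e^{uU(\varepsilon)}R(u,\varepsilon)$. Here $U$ is diagonal and holomorphic near $0$, with $U(0)=0$, and $R=I+\sum_{j\ge1}R_j(u)\varepsilon^j$, with $R_j$ rational and bounded at $u=\infty$. For each $\rho>0$ there is $C$ such that $\|R_j(u)\|\le C^j$ whenever $\operatorname{dist}(u,\mathcal R)\ge\rho$.*

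*Proof.* Write $c_1\star=\eta A(\varepsilon)$, so that $A(0)=\mu:=\operatorname{diag}(\mu_p)$. Since the $\mu_p$ are distinct, $QA=\Lambda Q$ for matrices $Q,\Lambda$ holomorphic near $0$, with $\Lambda$ diagonal and $Q(0)=I$. Define $U$ by $\varepsilon U'=\Lambda-\mu$, and put $M=e^{uU}\tilde RQ$. Then (2.1) becomes
$$\varepsilon\partial_\varepsilon\tilde R+u[\Lambda,\tilde R]=-\tilde RE,\qquad E=\varepsilon Q'Q^{-1}.$$
For the $(p,p')$ entry of the coefficient of $\varepsilon^j$, this reads
$$\big(j+u(\mu_p-\mu_{p'})\big)\tilde R_{j,pp'}=-u\sum_{i\ge1}(\Lambda_{i,p}-\Lambda_{i,p'})\tilde R_{j-i,pp'}-\sum_{i\ge1}(\tilde R_{j-i}E_i)_{pp'}.$$
The first sum vanishes when $p=p'$. So the $\tilde R_j$ are rational and bounded at infinity, and $\|\tilde R_j\|\le C^jK_1\cdots K_j$, where
$$K_j=\max_{p\ne p'}\max\Big(1,\frac{1+|u|}{|j+u(\mu_p-\mu_{p'})|}\Big).$$
If $j\le|u|/2$, then $K_j\le3$. For fixed $p,p'$, the denominators in increasing order are at least $\rho,\frac12,1,\frac32,\dots$. Hence the product of all the $K_j$ is at most $Ce^{C|u|}$, which is at most $C'^j$ when $j>|u|/2$. ∎

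For the rest of this section fix $\delta>0$, assume $|\lambda|\ge\delta$ and $|t|\le1$, and put
$$u=u_x(z),\qquad \varrho=|\lambda|(|z|+|z|^{-1}).$$
Thus $|u|=O(\varrho)$. Constants in $O(\varrho)$ are independent of $x,y,z$. We first solve a scalar problem. The argument which follows is modelled on the Riemann-Hilbert problems of [Ga-Mo-Ne].

**Lemma 4.2.** *Let $w$ be a nonzero integer and $v=wu$. There is a meromorphic function $b_w$ on $\mathbb C^*$ with the following properties.*

*(a) $b_w$ is bounded above and below near $z=0$, and $b_w\Gamma(-v)/\Gamma(1+v)$ is so near $z=\infty$.*

*(b) The function $b_w/\Gamma(1+v)$ is holomorphic without zeros on $\operatorname{Re}(z/w\lambda)\ge0$. The function $b_w/(\Gamma(1+v)\sin\pi v)$ is so on $\operatorname{Re}(z/w\lambda)\le0$. On its half-plane, each has the form*
$$z^{v+1/2}\exp\big(-w\log|\lambda|\,(\lambda/z+\bar\lambda z)+O(\varrho)\big).$$

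*Proof.* Put $r=|w\lambda|$ and $\xi=rz/w\lambda$, so that $v=r(1/\xi-\xi)+wt$. On $\pm\operatorname{Re}\xi\geq0$ define
$$f_\pm=(\pm\xi)^{v+1/2}\exp\big(-r(\log r-1)(1/\xi+\xi)\big),$$
$$\beta_+=\Gamma(1+v)f_+,\qquad\beta_-=2\pi f_-/\Gamma(-v).$$
By Stirling's formula, $\beta_\pm$ satisfy (a) on their half-planes.

Near the two imaginary half-axes, the reflection formula gives $\beta_+/\beta_-=(1-e^{\mp2\pi iv})^{-1}$, where $\pm$ is the sign of $\operatorname{Im}\xi$. The logarithm of this ratio is holomorphic, and $O(e^{-c\varrho})$ with $c>0$, in sectors about these half-axes. Its Cauchy integral splits it as $\phi_--\phi_+$, with $\phi_\pm$ holomorphic on the closed half-planes. Rotating the rays of integration shows that $\phi_\pm$ are uniformly bounded. Take $b_w=\beta_+e^{\phi_+}=\beta_-e^{\phi_-}$. ∎

**Proposition 4.3.** *There is $\varepsilon_0=\varepsilon_0(\delta)>0$ such that $S_{x,y}$ is pure whenever $|\lambda|\ge\delta$ and $y\le\varepsilon_0|\lambda|$. In particular, (A) holds.*

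*Proof.* By periodicity we may assume $|t|\le1$. Fix $\rho<\min(\delta,1/N)/2$, and call $z$ *regular* if $\operatorname{dist}(u,\mathcal R)\ge\rho$. Following (B1), suppose that $m$ is entire and that $mS_{x,y}$ vanishes at infinity. We must show that $m=0$.

*Step 1: normalization.* Put $U_p=U_p(y/\lambda)$ and
$$b_p=\exp\big(U_p\lambda/z+\bar U_p\bar\lambda z+2(\operatorname{Re}\tau_p)\bar\lambda z-\tau_pt\big)\prod_wb_w,\qquad \psi_p=(Mm)_p/b_p.$$
For small $\varepsilon_0$, Lemma 4.1 shows that $e^{-U_p\lambda/z}(Mm)_p$ is bounded at regular $z$ near $0$. Apply the same lemma at $z^\dagger$, in the definition of $S$. This shows that $\gamma_pe^{-\bar U_p\bar\lambda z}(Mm)_p=O(1/z)$ at regular $z$ near $\infty$. By Lemma 4.2(a), at regular points $\psi$ is bounded near $0$ and is $O(1/z)$ near $\infty$.

Let $\Omega$ be the region $\pi/6\le|\arg(z/\lambda)|\le5\pi/6$. There $|\operatorname{Im}u|\ge\varrho/2\ge\delta$. So all points of $\Omega$ are regular, and $\psi$ is holomorphic and bounded on $\Omega$.

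*Step 2: removing the poles.* Let $D_\pm$ be the sectors $|\arg(\pm z/\lambda)|\le\pi/3$. Write $\Phi(m)_p=a_p\psi_p$. By (2.2) and Lemma 4.2(b), on $D_+$ we have $a_p=\tilde a_p\prod_{w<0}\sin\pi wu$, where $\tilde a_p$ is holomorphic without zeros and
$$\log|\tilde a_p|=-\mu_p\log(|\lambda|/y)\operatorname{Re}(\lambda/z+\bar\lambda z)+\tfrac n2\log|z|+O(\varrho).\tag{4.1}$$

Let $(E^p)$ be the descending basis of $\mathcal K$. By Proposition 2.1, $\Phi(m)=\sum_pc_pE^p$ with $c_p$ holomorphic on $D_+$. The diagonal entry $E^p_p$ is $\prod_{w<0}\sin\pi wu$ times a unit. So
$$\psi_p^+:=c_pE^p_p/a_p$$
is holomorphic on $D_+$. Inverting the triangular matrix $(E^p_{p'})$ gives, at regular points,
$$\psi_p^+-\psi_p=\sum_{\mu_{p'}>\mu_p}O(e^{C\varrho})\,\frac{\tilde a_{p'}}{\tilde a_p}\,\psi_{p'}.$$
On $D_+$ we have $\operatorname{Re}(\lambda/z+\bar\lambda z)\ge\varrho/2$. So, for small $\varepsilon_0$, (4.1) gives
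$$|\psi^+-\psi|\le\varepsilon_0^{\varrho/4}|\psi|\quad\text{at regular points.}\tag{4.2}$$
The ascending basis gives in the same way a holomorphic $\psi^-$ on $D_-$ satisfying (4.2).

The non-regular points form disjoint discs in the coordinate $u$, lying inside $D_\pm$. By the maximum modulus principle on these discs, $\psi^\pm$ are bounded near $0$ and are $O(1/z)$ near $\infty$.

*Step 3: conclusion.* For $\theta\in\{\pi/6,\pi/3\}$, let $\Psi_\theta$ equal $\psi^\pm$ on $|\arg(\pm z/\lambda)|<\theta$, and $\psi$ elsewhere. It is sectionally holomorphic, bounded, and zero at infinity. So it is the Cauchy integral of its jumps along four rays in $\Omega$.

Given $z\in\Omega$, choose $\theta$ so that these rays are at angular distance at least $\pi/12$ from $z$. By (4.2),
$$|\psi(z)|\le2|\Psi_\theta(z)|\le C\,\sup_\Omega|\psi|\int_0^\infty\varepsilon_0^{\delta(r+1/r)/4}\,\frac{dr}r.$$
The integral tends to zero with $\varepsilon_0$. For small $\varepsilon_0$ it follows that $\psi=0$, hence $m=0$. ∎

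## §5 The classical loop

Let $Z=X^\zeta$ for some $\zeta$, and let $k$ be its locally constant dimension. Its cohomology is of type $(d,d)$, since it has finitely many fixed points. Choose a real homogeneous basis of $H_T^*Z$, each element supported on one component, and write $d_\alpha$ for half the degree of $\alpha$. For $s>0$ and a class $\phi$, define
$$S^Z_{s,\phi}(u,z)_{\alpha\alpha'}=\sum_p(-1)^k\,\frac{e^{-s\mu_pu}\,\phi_p(u)\,\alpha_p(zu)\,\overline{\alpha'_p(z^\dagger\bar u)}}{\prod_{w\in T_pZ}wu}.\tag{5.1}$$

Put $u=u_x(z)$, and consider the bundle with this transition matrix. A section over $\mathbb C$ is a vector $g=(g_p)$ in the span of the $(\alpha_p(zu))_p$. By Poincaré duality on $Z$, a section over $\mathbb CP^1\setminus\{0\}$ is a vector $\tilde g$ in the span of the $(\alpha_p(-u/z))_p$. The gluing is
$$\tilde g_p=z^{-k}e^{-s\mu_pu}\phi_p\,g_p.\tag{5.2}$$

The following is an equivariant form of the Hodge-Riemann relations. The proof uses Witten's deformation of Hodge theory [Wi].

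**Proposition 5.1.** *The loop $S^Z_{s,1}(u_x(z),z)$ is pure for every $x$, and polarized if $\lambda=0$.*

*Proof.* We may assume that $Z$ is connected. Regard $\eta_x$ as a section of $\mathcal O(2)$, and form the sheaf of algebras
$$\mathcal A_x=\Big(\bigoplus_dH_T^{2d}Z\otimes\mathcal O(-2d)\Big)\Big/(\eta-\eta_x).$$
The class $c_1$ gives a map $\mathcal O(-2)\to\mathcal A_x$. By (5.2), our bundle is $\mathcal A_x\otimes\mathcal O(k)$, twisted by the exponential of the image of $-s[1/z]\in H^1(\mathcal O(-2))$. The group $SU_2$ acts trivially on this $H^1$, and acts on the $\eta_x$ by rotations of $x$. So it suffices to treat $\lambda=0$.

By homogeneity, the loop is then
$$(-z)^{d_\alpha}z^{-d_{\alpha'}}B(\alpha,\alpha'),\qquad B(\alpha,\alpha')=\int_Ze^{sc_1}\alpha\bar\alpha'\ \Big|_{\eta=-t}.$$
Let $A_d$ be the span of the basis elements with $d_\alpha\le d$. We claim that *each nonzero class in $A_d/A_{d-1}=H^{2d}Z$ has a lift $\hat\alpha\in A_d$ with $B(\hat\alpha,A_{d-1})=0$ and $(-1)^dB(\hat\alpha,\hat\alpha)>0$.*

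Granting this, write $B=VDV^*$, with $V$ block lower unitriangular and $(-1)^dD_d>0$. Conjugating $V$ by $\operatorname{diag}((-z)^{d_\alpha})$ gives a polynomial matrix $b(z)$. The loop is $b(z)h\,b(z^\dagger)^*$ with $h=\bigoplus(-1)^dD_d>0$, as required.

To prove the claim, use the Cartan model at $\eta=-t$. The differential is $\mathrm d+\iota_\xi$, where $\xi$ is a real multiple of the generator of the circle action. The class $sc_1$ is represented by $\omega+f$, where $\omega$ is an invariant Kähler form and $\mathrm df=-\iota_\xi\omega$.

Let $L_\omega,\Lambda_\omega$ be the Lefschetz operators. The operator $\iota_\xi$ commutes with $\Lambda_\omega$, and $[\iota_\xi,L_\omega]=-\mathrm df\wedge$. Hence $[\Lambda_\omega,\mathrm df\wedge]=\iota_\xi$. Denote adjoints for the measure $e^f\mathrm{vol}$ by a subscript $f$. The Kähler identities give
$$[\Lambda_\omega,\mathrm d]+\iota_\xi=e^{-f}[\Lambda_\omega,\mathrm d]e^f=i(\bar\partial_f^*-\partial_f^*).\tag{5.3}$$
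Thus $i\bar\partial^*_f=[\Lambda_\omega,\partial]+\iota_{\xi^{0,1}}$. This anticommutes with $\partial$, since $\xi^{0,1}$ is antiholomorphic. So the weighted de Rham Laplacian preserves bidegrees.

A class in $H^{2d}Z$ therefore has an invariant representative $\alpha$ of type $(d,d)$ killed by $\mathrm d$, $\partial_f^*$ and $\bar\partial_f^*$. Put $\hat\alpha=e^{-\Lambda_\omega}\alpha$. We have
$$e^{\Lambda_\omega}(\mathrm d+\iota_\xi)e^{-\Lambda_\omega}=\mathrm d+[\Lambda_\omega,\mathrm d]+\iota_\xi,$$
so $\hat\alpha$ is equivariantly closed by (5.3).

Let $\mathsf w=e^{L_\omega}e^{-\Lambda_\omega}e^{L_\omega}$ be the Weyl element of $\mathfrak{sl}_2$. Then $e^{L_\omega}\hat\alpha=e^{\Lambda_\omega}\mathsf w\alpha$, and Weil's formula for the Hodge star gives $\mathsf w\alpha=(-1)^d*\alpha$. Hence, for a form $\alpha'$ of degree at most $2d$ with top component $\alpha'_{2d}$,
$$B(\hat\alpha,\alpha')=(-1)^d\int_Ze^f\,(*\alpha)\wedge\overline{\alpha'_{2d}}.$$
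This proves the claim. ∎

We also need stability under perturbation as $s\to\infty$.

**Proposition 5.2.** *Let $s_\nu\to\infty$ and $x_\nu\to x_0$, with $|x_\nu|=1$. Let $S_\nu$ be Hermitian loops such that, on $1/4\le|z|\le4$,*
$$S_\nu=S^Z_{s_\nu,\phi_\nu}(u_{x_\nu}(z),z)+E_\nu.$$
*Suppose that, uniformly there, $\phi_{\nu,p}\to1$ and $e^{Cs_\nu}E_\nu\to0$ for every $C$. Then $S_\nu$ is pure for large $\nu$.*

*Proof.* We omit $\nu$. Write $u=\xi_0+\xi_\infty$, with $\xi_0=t/2-\bar\lambda z$ and $\xi_\infty=t/2+\lambda/z$. The section $\eta_x$ of $\mathcal O(2)$ has two distinct zeros $z_\pm$. Since $|x|=1$, they can be labelled so that $\xi_0(z_\pm)=\pm\frac12$ if $z_\pm\neq\infty$, and $\xi_\infty(z_\pm)=\mp\frac12$ if $z_\pm\ne0$. Factor $\eta_x=\ell_+\ell_-$ accordingly, continuously in $x$ near $x_0$.

Glue along a fixed circle $|z|=\vartheta\in(\frac12,2)$ which avoids the limiting zeros. Choose small fixed discs about these zeros, disjoint from the circle. Let $n_p^\pm$ count the positive and negative weights of $T_pZ$. Outside the discs, use the diagonal frames
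$$g_p=\ell_+^{n_p^+}\ell_-^{n_p^-}e^{s\mu_p\xi_0},\qquad \tilde g_p=z^{-k}\ell_+^{n_p^+}\ell_-^{n_p^-}e^{-s\mu_p\xi_\infty}$$
on the inner and outer sides respectively. By (5.2), the transition matrix near the circle is $\operatorname{diag}(\phi_p)+e^{O(s)}E$, which tends to $I$.

On the disc about $z_+$, use the ascending basis of $H_T^*Z$. Its $p$-th element has $p$-th coordinate vanishing to order $n_p^+$ at $z_+$. Rescale it by a unit so that this coordinate agrees with the diagonal frame. Near the boundary of the disc, its $p'$-th coordinate relative to the diagonal frame is zero unless $\mu_{p'}\ge\mu_p$. For $\mu_{p'}>\mu_p$ it is
$$O\big(|e^{-s(\mu_{p'}-\mu_p)\xi_0}|\big)\quad\text{or}\quad O\big(|e^{s(\mu_{p'}-\mu_p)\xi_\infty}|\big),$$
according as the disc lies on the inner or outer side. Both tend to zero.

The descending basis serves in the same way at $z_-$. All transition matrices tend to $I$, so (B3) applies. ∎

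## §6 Near the axis

We shall show that, as $y\to0$, the loops near a point $(0,\kappa)$ of the axis are approximated by classical loops of $Z=X^\zeta$, where $\zeta=e^{2\pi i\kappa}$. This requires a basis adapted to $\kappa$, which plays the role of a fractional shift operator.

Let $\mathcal M=H_T^*(X)[z,y^{\pm1}]$. For $m\in\mathcal M$, expand
$$(Mm)_p=\sum_jm_{p,j}(\eta,z)\,y^j.$$
For real $\kappa$, give the term $(p,j)$ the *order* $j+\mu_p\kappa$. For $m\ne0$, let $o$ be the least order of a nonzero term. Define $\operatorname{in}_\kappa(m)_p=m_{p,\,o-\mu_p\kappa}$, interpreted as zero if $o-\mu_p\kappa\notin\mathbb Z$.

Put $a_w=\lceil w\kappa\rceil$ and
$$\epsilon_p^\kappa=e^{-\tau^0_p\kappa}\prod_wz^{a_w}\frac{\Gamma(1+wu)}{\Gamma(1+wu-a_w)}.$$
This is a rational function of $\eta$ and $z$.

**Lemma 6.1.** *We have $\operatorname{in}_\kappa(m)_p=\epsilon_p^\kappa\,\alpha_p(\eta-\kappa z)$ for some $\alpha\in H_T^*(Z)[z]$.*

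*Proof.* The module $H_T^*(Z)[z]$ is free over $\mathbb C[\eta,z]$, so it suffices to check the assertion at primes of height one. At $\eta=\kappa z$ we must check membership in $\mathcal K_\kappa$, by (K). At the other primes we must check that $\operatorname{in}_\kappa(m)_p/\epsilon^\kappa_p$ has no pole. Such a pole can lie only along $z=0$ or along $u=\kappa'\in\mathcal R$.

By Lemma 4.1, the lowest nonzero coefficient of $(Mm)_p$ is that of $(Rm)_p$. This is regular along $z=0$, where $\epsilon^\kappa_p$ is a unit.

Let $\kappa'$ be real. By Proposition 2.1, $\Phi(m)\in\mathcal K_{\kappa'}$ for every $y$. Multiply by the unit $(y^{-\mu_p(u-\kappa')})_p$. Membership in $\mathcal K_{\kappa'}$ is the vanishing of certain contour integrals about $\kappa'$, so it holds separately for each power $y^l$. Thus
$$\big(e^{\tau_p^0u}z^{-\mu_pu}\,\Gamma_p(u)^{-1}\,m_{p,\,l-\mu_p\kappa'}\big)_p\in\mathcal K_{\kappa'}.\tag{6.1}$$

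First take $\kappa'=\kappa$ and $l=o$. We have
$$e^{\tau_p^0u}z^{-\mu_pu}\Gamma_p(u)^{-1}\epsilon_p^\kappa=e^{\tau^0_p(u-\kappa)}\prod_w\frac{z^{a_w-wu}}{\Gamma(1+wu-a_w)}.$$
This is a unit of $\mathcal K_\kappa$, since $a_w-w\kappa\in[0,1)$ depends only on the eigenvalue of $\zeta$. The assertion at $\eta=\kappa z$ follows.

Next take $\kappa'>\kappa$. Suppose that $\operatorname{in}_\kappa(m)_p=m_{p,j}\ne0$, and put $l=j+\mu_p\kappa'$. If $\mu_{p'}>\mu_p$, the term $(p',l-\mu_{p'}\kappa')$ has order less than $o$, so it vanishes. Expanding (6.1) in the descending basis, we see that $m_{p,j}/\Gamma_p$ vanishes at $\kappa'$ to order at least
$$\#\{w<0:\ w\kappa'\in\mathbb Z\}.$$
This is exactly the order of the pole of $\prod_w\Gamma(1+wu-a_w)$ at $\kappa'$. So $m_{p,j}/\epsilon^\kappa_p$ is regular there.

For $\kappa'<\kappa$ use the ascending basis. ∎

**Lemma 6.2.** *Let $\kappa\ge0$, and choose a basis $(\alpha)$ of $H_T^*Z$ as in §5. There is a basis $(m^\alpha)$ of $\mathcal M$ over $\mathbb C[\eta,z,y^{\pm1}]$ with $\operatorname{in}_\kappa(m^\alpha)_p=\epsilon^\kappa_p\alpha_p(\eta-\kappa z)$.*

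*Proof.* It suffices to find one basis of $\mathcal M$ whose initial terms give some basis of $H_T^*(Z)[z]$. Indeed, $\mu_p\kappa$ is constant modulo $\mathbb Z$ on each component of $Z$, and each initial term is supported on one residue class. Within a class we can equalize the orders by powers of $y$, and then make any change of basis over $\mathbb C[\eta,z]$.

For $\kappa=0$, take the $e_a$. Suppose that the lemma holds at $\kappa\in\mathcal R$, and put $\kappa''=\kappa+1/N$. Choose a basis $(m^p)$ whose initial terms are given by the ascending basis of $H_T^*Z$.

Let $\kappa<\kappa'<\kappa''$. Two distinct terms can have equal order only at points of $\mathcal R$. Hence $\operatorname{in}_{\kappa'}(m^p)$ has a single nonzero entry, at $p$. This entry is
$$\epsilon_p^\kappa\prod_{w>0,\ w\kappa\in\mathbb Z}w(\eta-\kappa z),$$
which is a nonzero constant times $\epsilon_p^{\kappa'}$. This proves the lemma at $\kappa'$, where the fixed locus is finite.

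At $\kappa''$ the same term still has least order, and can be tied only with terms at points $p'$ with $\mu_{p'}<\mu_p$. By Lemma 6.1, the initial terms define classes on the fixed locus of $e^{2\pi i\kappa''}$, and they have the triangularity of the descending basis. Up to nonzero constants, their diagonal entries are
$$\epsilon_p^{\kappa'}/\epsilon_p^{\kappa''}=\prod_{w<0,\ w\kappa''\in\mathbb Z}w(\eta-\kappa''z).$$
So they form a basis, and the induction continues. ∎

**Proposition 6.3.** *Let $y_\nu\to0$ and $x_\nu\to(0,\kappa)$, with $\kappa\geq0$. Then $S_{x_\nu,y_\nu}$ is pure for large $\nu$. If $x_\nu=0$ for all $\nu$, it is polarized for large $\nu$.*

*Proof.* We may pass to subsequences, and we omit $\nu$. Use the basis $y^{-o_\alpha}m^\alpha$, where $o_\alpha$ is the order of $m^\alpha$. This change of basis affects neither purity nor polarization.

Put $s=-2\log y$ and $u'=u-\kappa$. The reflection formula gives
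$$z^{a}\,\overline{(z^\dagger)^{a}}\ \frac{\Gamma(1+v)^2}{\Gamma(1+v-a)^2}\cdot\frac{\Gamma(-v)}{\Gamma(1+v)}=\frac{\Gamma(a-v)}{\Gamma(1+v-a)}.$$
So the initial terms contribute $S^Z_{s,\phi}(u',z)$ to the matrix $S$, where
$$\phi_p=e^{2(\operatorname{Re}\tau_p^0)u'}\prod_{w\kappa\in\mathbb Z}\frac{\Gamma(1-wu')}{\Gamma(1+wu')}\prod_{w\kappa\notin\mathbb Z}\frac{\Gamma(\theta_w-wu')}{\Gamma(1-\theta_w+wu')},\qquad\theta_w=a_w-w\kappa.$$
This is a class on $Z$, holomorphic near $u'=0$. Its value at $u'=0$ is a positive constant on each component. After rescaling the basis we may take that constant to be $1$.

The other terms have order larger by at least some fixed $g>0$. On a small circle $|u'|=\rho$ avoiding $\mathcal R$, and for $1/4\le|z|\le4$, they contribute $O(y^{g-2\rho\max|\mu_p|})$. Take $\rho$ small enough that this exponent is positive. Both $S$ and $S^Z_{s,\phi}$ are holomorphic for $|u'|\le\rho$. By the maximum modulus principle, throughout this disc,
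$$S=S^Z_{s,\phi}(u',z)+O(e^{-cs}),\qquad c>0.$$

Put $x'=x-(0,\kappa)$ and $r=\max(|x'|,1/s)$, so that $r\to0$. Rescale $u'$ by $r$, and divide each basis element by $r^{d_\alpha-k/2}$. The loop becomes
$$S^Z_{sr,\phi_r}\big(u_{x'/r}(z),z\big)+O(s^Ce^{-cs}),\qquad\phi_r(u)=\phi(ru).$$
We may assume that $x'/r$ converges. There are two cases.

If $sr$ tends to a finite limit, the loops converge to a loop of Proposition 5.1. By (B2) they are eventually pure. If $x=0$ they are eventually polarized.

If $sr\to\infty$, then $|x'/r|=1$ and $sr=o(s)$. Proposition 5.2 applies, with $sr$ in place of $s$. ∎

Finally we give the proof of the main theorems.

*Proof of Theorems 2.3, 1.3 and 1.2.* Statement (A) was proved in Proposition 4.3. By Proposition 3.2 it remains to prove (B).

Suppose that there were loops $S_{x_\nu,y_\nu}$, not pure, with $y_\nu\to0$. By periodicity we may assume that $t_\nu\to\kappa$, with $t_\nu\in[0,1]$. Proposition 4.3 forces $\lambda_\nu\to0$, and this contradicts Proposition 6.3. So, for all small $y$, the loop $S_{x,y}$ is pure for every $x$.

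By Proposition 6.3 it is polarized at $x=0$ for all small $y$. By (B2) it is then polarized for every $x$. This proves (B), and hence Theorem 2.3. Since $\tau^0$ was arbitrary, Theorems 1.3 and 1.2 follow. ∎
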